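# The quadratic MacMahon formula for spin threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute Levine's quadratic Donaldson–Thomas invariants of the Hilbert schemes of points on every smooth projective spin threefold, over any perfect field of characteristic different from 2. The answer is a product formula in the Grothendieck–Witt ring. Its signature over $\mathbb R$ proves the conjecture of Viergever and Levine. We also prove the numerical MacMahon formula in odd characteristic.

## 1. Introduction

Let $k$ be a perfect field of characteristic $\ne2$. A *threefold* is a smooth quasi-projective $k$-scheme of pure dimension 3, not necessarily connected. Put $M(q)=\prod_{m\ge1}(1-q^m)^{-m}$. For a projective threefold $X$, put
$$c(X)=\deg c_3(T_X\otimes K_X),\qquad I_n(X)=\deg[\mathrm{Hilb}^nX]^{\rm vir}.$$
In characteristic zero,
$$\sum_n I_n(X)q^n=M(-q)^{c(X)}.\tag{1}$$
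This was conjectured, and proved for toric $X$, in [MNOP]. It was proved for Calabi–Yau threefolds in [BF], and in general by Li [Li] and Levine–Pandharipande [LP].

A *spin structure* is an isomorphism $K_X\cong L^{\otimes2}$. Levine [L2] showed that it orients the obstruction theory of $\mathrm{Hilb}^nX$. His motivic virtual class [L1] then has a degree $\mathrm{DT}_n(X)\in GW(k)$, of rank $I_n(X)$. Write $\tilde I_n(X)$ for its image in the Witt ring $W(k)$.

**Previous results.** For $\mathbb P^3_{\mathbb R}$, Viergever [Vi] proved that the odd invariants vanish and found $(\tilde I_2,\tilde I_4,\tilde I_6)=(10,25,-50)$. Levine and Viergever [LV] proved that the series of $(\mathbb P^1)^3$ is $M(q^2)^{-8}$ with coefficients in $W(k)\otimes\mathbb Q$. They also computed a localized variant for certain other toric threefolds. Modifying a conjecture of [Vi], they conjectured that every real projective spin threefold satisfies
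$$\sum_n\tilde I_n(X)q^n=M(\epsilon q^2)^{\epsilon\tilde I_2(X)}\quad\text{for some }\epsilon=\pm1.\tag{2}$$
They suggested that $c(X)=2\epsilon\tilde I_2(X)$, and asked for a formula in $GW(k)$. Even the vanishing for all odd $n$ was known only for these two threefolds. A different arithmetic refinement, for $\mathbb A^3$, is computed in [EW].

**Theorem A.** *Let $X$ be a projective spin threefold over $k$. Then $c=c(X)$ is even, and in $GW(k)[[q]]$,*
$$\sum_{n\ge0}\mathrm{DT}_n(X)(-q)^n=\prod_{m\ge1}\Big((1-q^m)\big(1-\langle-1\rangle q^m\big)\Big)^{-mc/2}.$$
*In particular, $\sum_n\tilde I_n(X)q^n=M(q^2)^{c/2}$ in $W(k)[[q]]$.*

Sign conventions for determinants, which [L2] does not fix, can change the orientation by $(-1)^{\binom n2}$. We fix ours in §3.3. The other choice gives $M(-q^2)^{c/2}$, which reproduces Viergever's numbers. Thus Theorem A proves (2) and the identity $c=2\epsilon\tilde I_2$, with $\epsilon$ depending only on the convention. It also determines the invariants integrally, including the torsion that signatures cannot detect.

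In positive characteristic, the rank of this formula requires the following result, which appears to be new.

**Theorem B.** *Formula (1) holds for every projective threefold in odd characteristic.*

The main step toward Theorem A is an invariance statement.

**Theorem C.** *Let $k$ be uncountable, $X$ a projective spin threefold, and $A$ a finite étale $k$-algebra. Regard $X_A=X\times\operatorname{Spec}A$ as a spin threefold over $k$. Then $\tilde I_n(X_A)$ depends on $A$ only through $\dim_kA$.*

We express $\mathrm{DT}_n$ as a Serre duality form and reduce it, by dévissage, to forms built from vector bundles on $X$. For these, Theorem C follows from the oddness of $\dim X$. Comparing $X\sqcup X$ with its generic quadratic twist then gives a recursion, which we solve.

The use of Serre duality follows the treatment of Euler numbers suggested by Hopkins, Raksit and Serre and developed in [LR, BW]. The twisted virtual structure sheaf comes from [NO]. The use of locality and of the strata of the symmetric product is inspired by [Li] and [Ok].

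## 2. Virtual degrees as Serre duality forms

We use Grothendieck duality for separated derived schemes almost of finite type over $k$; see [GR] in characteristic zero and [Sc, Lecture VIII] in general. The dualizing complex $\omega$ is functorial for étale maps, and $\mathbb D=R\mathcal Hom(-,\omega)$ is a duality on complexes with bounded coherent cohomology. Proper pushforward commutes with $\mathbb D$ by means of a trace map. Traces are compatible with composition, étale base change, products and field extension.

A *graded form* is a finite-dimensional graded vector space $V$ with a perfect graded-symmetric pairing of degree zero. With $h=\langle1\rangle+\langle-1\rangle$, its class is
$$[V]=[V^0]+\sum_{i>0}(-1)^i(\dim V^i)\,h\in GW(k).$$
This class is additive and multiplicative.

Let $\mathbf Y$ be quasi-smooth of virtual dimension zero, with classical truncation $Y$ and obstruction theory $\mathbb E=\mathbb L_{\mathbf Y}|_Y$. Locally, $\mathbf Y$ is the derived zero locus of $N$ functions on a smooth $N$-fold. Self-duality of the Koszul complex shows that $\omega_{\mathbf Y}$ is a line bundle and gives the fundamental local isomorphism
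$$\theta:\omega_{\mathbf Y}|_Y\cong\det\mathbb E.$$
We fix its sign, for each $N$, by requiring it to be the identity for the origin of $\mathbb A^N$.

As in the classical case, $\theta$ is independent of the presentation. Two systems of equations in one ambient space differ near $Y$ by an invertible matrix, which identifies their Koszul complexes. Two ambient spaces are compared in their product, which étale locally amounts to adding variables and setting them to zero. It follows that $\theta$ commutes with étale maps. It also commutes with products: the two sides differ by a sign depending only on the ambient dimensions, and they agree for points.

An orientation $\rho:\det\mathbb E\cong\mathcal L^{\otimes2}$ thus gives a square root of $\omega_{\mathbf Y}|_Y$. Square roots form a gerbe under the étale group $\mu_2$. So this root extends, uniquely up to contractible choice, to a square root $\hat{\mathcal O}$ of $\omega_{\mathbf Y}$. If $Y$ is proper, Serre duality makes $H^*(\mathbf Y,\hat{\mathcal O})$ a graded form.

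**Proposition 2.1.** *Suppose $Y$ is projective and some line bundle on $\mathbf Y$ is ample on $Y$. Then Levine's degree $\deg^\rho[Y]^{\rm vir}\in GW(k)$ equals $[H^*(\mathbf Y,\hat{\mathcal O})]$.*

*Proof.* Levine's class comes from the twisted Borel–Moore group $\mathbb S^{BM}(Y,\mathbb E)$ of the sphere spectrum. By localization and Morel's connectivity theorem, this group is generated by the groups $GW(k(y))$ of closed points. On these, the degrees in Chow–Witt theory and in Hermitian $K$-theory are both the transfer. So we may compute in Hermitian $K$-theory.

By Serre vanishing, sections of a high power of the ample bundle lift from $Y$ to $\mathbf Y$. This gives a closed immersion $i:\mathbf Y\to P=\mathbb P^N$, where we take $N$ even. The oriented virtual class and the form $i_*\hat{\mathcal O}$ both lie in the group with supports $GW_Y^{[N]}(P,K_P)$. We claim they are equal.

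By homotopy invariance and excision, we may pull back to a Jouanolou cover of $P$, and then to an affine étale neighbourhood $Q$ of the preimage $\tilde Y$ of $Y$. Vector bundles and their isomorphisms lift along henselian pairs. So for suitable $Q$, the normal bundle $\mathcal N$ of $i$ and its relative orientation extend to a bundle $V$ on $Q$. Put $\tilde{\mathbf Y}=\mathbf Y\times_PQ$. Since $V^\vee$ is projective, the map $V^\vee\to\mathcal N^\vee|_{\tilde Y}$ lifts to the fibre of $\mathcal O_Q\to\mathcal O_{\tilde{\mathbf Y}}$. This gives a section $s$ of $V$ whose derived zero locus, after shrinking $Q$, is $\tilde{\mathbf Y}$.

By its definition in [L1], the virtual class pulls back to the class obtained by specializing $[Q]$ to the cone $C_{\tilde Y/Q}\subset V$ and intersecting with the zero section. The graphs of $s/t$ embed the deformation space in $V\times\mathbb A^1$. Specialization commutes with intersection with the zero section, and scaling by $t$ has square determinant. So this class is the pullback by $s$ of the Thom class of $V$.

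In Hermitian $K$-theory, that pullback is the Koszul complex of $s$ with its standard form, twisted by the orientation [LR, §8; BW]. By the definition of $\theta$, this is the pullback of $i_*\hat{\mathcal O}$. The sign conventions, which depend only on $N$, match because both give degree $\langle1\rangle$ to a reduced rational point. This proves the claim.

Finally, pushforward along $P\to\operatorname{Spec}k$ in Hermitian $K$-theory is given by Serre duality [LR, §8]. ∎

## 3. Locality

### 3.1. Natural objects

Let $\mathsf{Spin}$ be the category of spin threefolds, whose morphisms are étale maps together with an isomorphism of spin structures. Let $\mathbb A$ denote $\mathbb A^3$ with its standard spin structure. Every spin threefold has an étale cover by objects mapping to $\mathbb A$: choose étale coordinates and extract the square root of a unit.

Fix $n$. For $f:X'\to X$ étale, let $U_f\subset S^nX'$ be the open set of cycles on whose geometric support $f$ is injective. The map $U_f\to S^nX$ is étale. The Hilbert–Chow morphism of $X'$ over $U_f$ is the pullback of that of $X$.

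Let $J$ be the category of pairs $j=(X,U)$, with $X\in\mathsf{Spin}$ and $U\subset S^nX$ open. A morphism $(X',U')\to(X,U)$ is a morphism $f$ of $\mathsf{Spin}$ with $U'\subset U_f$ and $f(U')\subset U$. Put $S_j=U$ and $\mathrm{Hilb}_j=\mathrm{Hilb}^n(X)|_U$. A *natural* sheaf or complex on such a diagram is a family of sheaves or complexes, one for each $j$, with coherent pullback isomorphisms.

Every $j$ is covered by objects mapping to $j_0=(\mathbb A,S^n\mathbb A)$. Indeed, take the disjoint union of charts around the points of a cycle, and translate them so that the images of the points are distinct. (If $k$ is finite, first extend the scalars of the charts.) So exactness, vanishing and dimension of support can be tested on $j_0$.

### 3.2. The derived Hilbert scheme

For a simplicial $k$-algebra $R$, let $\mathbf{Hilb}^n(X)(R)$ be the space of the following data:

- a subscheme $Z\in\mathrm{Hilb}^n(X)(\pi_0R)$;
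- a lift to $X_R$ of the perfect complex $\mathcal I_Z$, together with its trivialization $\det\mathcal I_Z\cong\mathcal O$.

For projective $X$, this is the usual open substack of the derived stack of complexes with trivial determinant. It is a quasi-smooth derived scheme with truncation $\mathrm{Hilb}^nX$. It induces the Donaldson–Thomas obstruction theory [HT, STV], with
$$\mathbb E^\vee=Rp_*R\mathcal Hom(\mathcal I,\mathcal I)_0[1].$$
The line bundle $\det Rp_*\mathcal I(m)^{-1}$ is ample on the truncation for $m\gg0$, so Proposition 2.1 applies.

Away from $Z$, a lift is a trivialized line bundle, so the space of lifts there is contractible. By Nisnevich excision, the space of lifts is unchanged when $X_R$ is replaced by an étale neighbourhood of $Z$. We may therefore define it as the colimit over all such neighbourhoods.

This description is functorial in $J$. It identifies $\mathbf{Hilb}_{j'}\to\mathbf{Hilb}_j$ with the unique étale extension of $\mathrm{Hilb}_{j'}\to\mathrm{Hilb}_j$. It also gives representability for non-projective $X$, by étale gluing from $\mathbb A\subset\mathbb P^3$. We obtain proper maps of diagrams
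$$\mathbf{Hilb}\xleftarrow{\ \iota\ }\mathrm{Hilb}\xrightarrow{\ \pi\ }S,$$
whose transition squares are cartesian.

### 3.3. The orientation

For a line bundle $F$ on $X$, write $F^{[n]}=p_*(F\otimes\mathcal O_Z)$. Levine's orientation [L2, §§4–5] is an isomorphism
$$\rho_n:\det\mathbb E\cong(\det\mathcal O^{[n]}\otimes\operatorname{Nm}L)^{-2}=(\det L^{[n]})^{-2}.$$
We recall its construction. The presentation $\mathcal I=[\mathcal O\to\mathcal O_Z]$ filters $R\mathcal Hom(\mathcal I,\mathcal I)_0$, with graded pieces
$$\mathcal O_Z[-1],\qquad R\mathcal Hom(\mathcal O_Z,\mathcal O_Z),\qquad R\mathcal Hom(\mathcal O_Z,\mathcal O)[1].$$
The determinants of their pushforwards are computed using three isomorphisms:

- the duality $Rp_*R\mathcal Hom(\mathcal O_Z,\mathcal O)\cong(K_X^{[n]})^\vee[-3]$;
- the unique trivialization of $\det\mathcal O_Z$ extending the evident one off $Z$;
- Deligne's isomorphism $\det p_{Z*}F\cong\operatorname{Nm}\det F$, for $F$ perfect of rank zero on $Z$.

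Each depends only on an étale neighbourhood of $Z$. Hence $\rho_n$ is natural. By §2, so is $\hat{\mathcal O}$, with its symmetric isomorphism $\hat{\mathcal O}\cong\mathbb D\hat{\mathcal O}$.

Each step is also additive for $Z=Z_1\sqcup Z_2$, of lengths $a$ and $b$, up to the Koszul sign for interchanging determinants of ranks $\pm a$ and $\pm b$. Thus $\rho_{a+b}=\delta^{ab}\rho_a\otimes\rho_b$, where $\delta=\pm1$ depends only on conventions. Multiplying $\rho_n$ by $\delta^{\binom n2}$, we arrange that
$$\rho_{a+b}=\rho_a\otimes\rho_b,\tag{3}$$
where the factors in a tensor square are reordered without signs. This is the convention of Theorem A. A further change by $(-1)^n$ has no effect, since we will show that $\mathrm{DT}_n$ is hyperbolic for odd $n$.

## 4. Witt groups of natural complexes

Let $Y$ be one of the diagrams $\mathbf{Hilb}$, $\mathrm{Hilb}$, $S$. Let $\mathcal D(Y)$ be the homotopy category of the objects of $\lim_j\mathrm{QCoh}(Y_j)$ with bounded coherent cohomology. The transition maps are étale, so truncations, $\mathbb D$, $\iota_*$ and $R\pi_*$ are computed termwise. Thus $\mathcal D(Y)$ is a triangulated category with duality, and the pushforwards preserve duality [CH].

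Write $W(Y)$ for the Witt group of $\mathcal D(Y)$. For projective $X$, evaluation at $(X,S^nX)$ followed by Serre duality on $H^0$ gives a homomorphism
$$\textstyle\int_X:W(Y)\to W(k).$$
It is compatible with the pushforwards. By Proposition 2.1, $\int_X[\hat{\mathcal O}]=\tilde I_n(X)$.

We use two general facts, for categories in which 2 is invertible.

- A thick subcategory stable under duality gives a long exact localization sequence of shifted Witt groups [Ba].
- The Witt group of a finite-length abelian category is generated by forms on simple objects. Indeed, a simple subobject $F$ either splits off orthogonally or is isotropic, and in the second case we pass to $F^\perp/F$.

The next lemma is also standard (compare [Yo]).

**Lemma 4.1.** *Let $\mathcal T$ be a triangulated category with duality, with 2 invertible. Suppose it has a bounded $t$-structure whose heart satisfies $\mathbb D\mathcal A=\mathcal A[d]$. Then $W(\mathcal T)=0$ for odd $d$, and $W(\mathcal T)=W(\mathcal A[d/2])$ for even $d$.*

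*Proof.* Put $e=-d/2$. For a form $(F,\phi)$, let $F_0=H^e(F)[-e]$, with the induced form $\phi_0$; set $F_0=0$ if $d$ is odd. Put $F'=\tau^{\le e}F$. Then $\mathbb DF'\cong\tau^{\ge e}F$, and there is a Mayer–Vietoris triangle
$$F'\to F\oplus F_0\to\mathbb DF'\xrightarrow{w}F'[1].$$
Its first two maps are adjoint for the form $\phi\oplus-\phi_0$. Since $\operatorname{Hom}(F'[1],\mathbb DF')=0$, these maps determine $w$ [BBD, 1.1.10]. The triangle is therefore self-dual, so $\phi\oplus-\phi_0$ is metabolic and $[F]=[F_0]$.

Conversely, if $F$ has a Lagrangian $F''$, the long exact cohomology sequence shows that the image of $H^e(F'')$ is a Lagrangian of $F_0$. So $F\mapsto F_0$ is well defined on Witt groups. ∎

Let $\mathcal D_d\subset\mathcal D(Y)$ consist of the complexes with support of dimension $\le d$, and let $\mathcal A_d$ be its heart. The quotient $\mathcal Q_d=\mathcal D_d/\mathcal D_{d-1}$ has a bounded $t$-structure with heart $\mathcal A_d/\mathcal A_{d-1}$.

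For $F\in\mathcal A_d$, local duality shows that $H^{-i}(\mathbb DF)$ vanishes for $i>d$ and has support of dimension $\le i$. Hence Lemma 4.1 applies to $\mathcal Q_d$, and to all its shifted dualities.

**Proposition 4.2.** *There is a class $\alpha_n\in W(S)$ with $\int_X\alpha_n=\tilde I_n(X)$ for every projective spin threefold $X$.*

*Proof.* The functor $\iota_*$ is $t$-exact, preserves duality and supports, and is an equivalence on hearts. By Lemma 4.1, it induces isomorphisms on all shifted Witt groups of each $\mathcal Q_d$. Localization and the five lemma then show that $\iota_*:W(\mathrm{Hilb})\to W(\mathbf{Hilb})$ is an isomorphism. Take $\alpha_n=R\pi_*\iota_*^{-1}[\hat{\mathcal O}]$. ∎

## 5. Natural bundles on products

In §§5–7 the field $k$ is uncountable.

Let $X^{\langle m\rangle}\subset S^mX$ be the reduced small diagonal. In characteristic zero it is $X$. In characteristic $p$ it is the Frobenius twist $X^{(p^a)}$, where $p^a$ exactly divides $m$. To see this, restrict symmetric tensors to the diagonal. Their images are spanned by functions $\binom{m}{m_1,\dots,m_r}\prod f_i^{m_i}$. The coefficient vanishes unless $p^a$ divides every $m_i$, while $\binom m{p^a}\ne0$.

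In either case $X^{\langle m\rangle}$ is a smooth threefold, and the construction preserves étale covers. Moreover $(X_A)^{\langle m\rangle}=(X^{\langle m\rangle})_A$, and translations of $\mathbb A$ act transitively on the $k$-points of $\mathbb A^{\langle m\rangle}\cong\mathbb A^3$.

Let $\lambda=(\lambda_1,\dots,\lambda_\ell)$ be a sequence of positive integers. Let $\mathcal N_\lambda$ be the abelian category of systems of coherent sheaves
$$E(X_1,\dots,X_\ell)\quad\text{on}\quad\textstyle\prod_iX_i^{\langle\lambda_i\rangle},$$
compatible with pullback along all morphisms of $\mathsf{Spin}^\ell$.

By étale descent, a morphism in $\mathcal N_\lambda$ is a homomorphism $u$ between the values at $(\mathbb A,\dots,\mathbb A)$ that satisfies, in each variable separately,
$$f^*u=g^*u\quad\text{for all }f,g:V\rightrightarrows\mathbb A\text{ in }\mathsf{Spin}\text{ with }V\text{ affine}.\tag{4}$$
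A *box product* is an object $P_1\boxtimes\dots\boxtimes P_\ell$ with $P_i\in\mathcal N_{\lambda_i}$. Description (4) gives
$$\operatorname{Hom}(\boxtimes_iP_i,\boxtimes_iP_i')=\textstyle\bigotimes_i\operatorname{Hom}(P_i,P_i').\tag{5}$$

**Lemma 5.1.** *Every object of $\mathcal N_\lambda$ is locally free of constant rank. The category has finite length and finite-dimensional Hom spaces.*

*Proof.* At $(\mathbb A,\dots,\mathbb A)$, the non-free locus is a proper closed subset stable under translations, so it is empty. The rank bounds the length. A morphism vanishing at the origin vanishes at all $k$-points, and hence is zero. ∎

**Proposition 5.2.** *Every simple object $E$ of $\mathcal N_\lambda$ is a direct summand of a box product.*

*Proof.* We first show, by induction on $\ell$, that $E$ is a quotient of a box product of simple objects. Let $\ell\ge2$. Write $T=\prod_{i\ge2}X_i^{\langle\lambda_i\rangle}$, and let $B$ be the affine space obtained when all these $X_i$ equal $\mathbb A$. Restricting $E$ to $0\in B$ gives a nonzero object $P\in\mathcal N_{\lambda_1}$.

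Let $Q$ be the sheaf on $T$ of homomorphisms $P\boxtimes\mathcal O_T\to E(-,X_2,\dots,X_\ell)$ that are natural in the first variable. It is the subsheaf of
$$\mathcal H=\mathrm{pr}_{T*}\mathcal Hom\big(P(\mathbb A)\boxtimes\mathcal O_T,\ E(\mathbb A,X_2,\dots,X_\ell)\big)$$
cut out by the equations (4) in that variable. These equations are $\mathcal O_T$-linear with values in flat sheaves, so they can be checked at the generic points of $T$. Hence $Q$ is quasi-coherent and commutes with étale base change.

By translation, a section of $Q$ is determined by its restriction to $0\times T$. So $Q$ is coherent. It defines an object of $\mathcal N_{(\lambda_2,\dots,\lambda_\ell)}$, with an evaluation map $P\boxtimes Q\to E$.

We claim $Q\ne0$. Take $T=B$. Vector bundles on affine space are free, so the equations form a matrix over $\mathcal O(B)$ with countably many columns. Suppose they have no nonzero solution over $k(B)$. Then for each $r$, some $r\times r$ minor $\Delta_r$ of the first $r$ columns is nonzero. Since $k$ is uncountable, there is $b\in B(k)$ with $\Delta_r(b)\ne0$ for all $r$. There is then no nonzero natural map $P\to E|_b$. But translation by $b$ gives an isomorphism $P\cong E|_b$, a contradiction.

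So the evaluation map is nonzero. Passing to composition factors, we may assume $P$ and $Q$ are simple. The inductive hypothesis for $Q$ completes the induction.

Apply this result to $E$ and to $E^\vee$. It exhibits $E$ as the image of a nonzero map $u$ between two box products of simple objects. By (5), these box products are isomorphic, say to $\boxtimes_iP_i$. Their endomorphism algebra $\bigotimes_i\operatorname{End}(P_i)$ is semisimple, because $k$ is perfect. Choose $v$ in it with $uvu=u$. Then $E$ is the image of the idempotent $uv$. ∎

## 6. Generators of $W(S)$

Let $\lambda$ be a partition of $n$ with $\ell$ parts. Its stabilizer $\Gamma\subset\mathfrak S_\ell$ is a product of symmetric groups. Put $X^\lambda=\prod_iX^{\langle\lambda_i\rangle}$. Addition of cycles gives a finite map
$$\sigma:X^\lambda\to S^nX,$$
compatible with pullback along morphisms of $J$.

Let $S_\lambda$ be the reduced stratum of cycles of type $\lambda$. On the locus of $\ell$ distinct points, $\sigma$ is unramified and its geometric fibres are free $\Gamma$-orbits. So this locus is a $\Gamma$-torsor over $S_\lambda$. Let $\mathcal N_\lambda^\Gamma$ be the category of $\Gamma$-equivariant objects of $\mathcal N_\lambda$.

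**Lemma 6.1.** *The functor $E\mapsto(\sigma_*E(X,\dots,X))^\Gamma|_{S_\lambda}$ is an equivalence from $\mathcal N_\lambda^\Gamma$ to natural coherent sheaves on $S_\lambda$.*

*Proof.* Given a natural sheaf $F$ on $S_\lambda$, define $E(X_1,\dots,X_\ell)$ by pulling back along
$$\textstyle\prod_iX_i^{\langle\lambda_i\rangle}\to S_\lambda(X_1\sqcup\dots\sqcup X_\ell).$$
This is natural in each variable and $\Gamma$-equivariant. The fold map $X\sqcup\dots\sqcup X\to X$ identifies $E(X,\dots,X)$ equivariantly with $\sigma^*F$ on the locus of distinct points. Descent along the torsor recovers $F$. Starting instead from $E$, the inclusions $X_i\to\bigsqcup_jX_j$ show that the composite construction recovers $E$. ∎

Suppose $\ell$ is even. By a *form on* $E\in\mathcal N_\lambda^\Gamma$ we mean a natural, invariant, nondegenerate symmetric form on $E[3\ell/2]$, with values in the dualizing complex $\Omega^{3\ell}[3\ell]$. Such a form pushes forward under $\sigma$.

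Let $G\subset\Gamma$ be a subgroup whose order is invertible in $k$. The pushed-forward form restricts nondegenerately to the direct summand $(\sigma_*E)^G[3\ell/2]$. We call the resulting class in $W(S)$ *standard* if $E$ is semisimple as an object of $\mathcal N_\lambda$.

The following lemma, an induction argument in the style of Solomon and Dress, is needed only in characteristic $p$.

**Lemma 6.2.** *Let $p$ be odd, and let $G$ run over the subgroups of $\Gamma$ of order prime to $p$. The permutation modules $\mathbb F_p[\Gamma/G]$ generate an ideal of the Grothendieck ring $R$ of $\mathbb F_p\Gamma$-modules that contains an odd integer. With their permutation forms, they generate the unit ideal of the Witt ring $W(\mathbb F_p\Gamma)$.*

*Proof.* The Brauer characters of $\Gamma$ are integer-valued, so they embed $R$ in a finite product of copies of $\mathbb Z$. Every maximal ideal containing 2 is therefore the kernel of evaluation modulo 2 at some $p$-regular element $g$.

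Let $C$ be the odd part of $\langle g\rangle$, and let $G/C$ be a Sylow 2-subgroup of $N_\Gamma(C)/C$. Then $p\nmid|G|$, and
$$|(\Gamma/G)^g|\equiv|(\Gamma/G)^C|=[N_\Gamma(C):G]\equiv1\pmod2.$$
So our modules generate the unit ideal of $R/2$. Since $R$ is finitely generated as an abelian group, this proves the first assertion.

Every simple $\mathbb F_p\Gamma$-module is absolutely simple and carries a nondegenerate invariant symmetric form [Ja, §11]. Hence $W(\mathbb F_p\Gamma)\to R/2$ is a well-defined surjection, whose kernel is generated by the fundamental ideal of $W(\mathbb F_p)$. That ideal has square zero, and the second assertion follows. ∎

**Proposition 6.3.** *The standard classes generate $W(S)$.*

*Proof.* By Lemmas 5.1 and 6.1, the support of a natural sheaf is a union of strata. So $\mathcal Q_d=0$ unless $d=3\ell$. By Lemma 4.1, $W(\mathcal Q_{3\ell})=0$ for odd $\ell$. By localization, it suffices to show for even $\ell$ that the standard classes with $\ell$ parts generate $W(\mathcal Q_{3\ell})$.

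Let $\nu$ be the inclusion of the open set of cycles with at least $\ell$ distinct points. The exact functor $\nu^*$ on $\mathcal A_{3\ell}$ has kernel $\mathcal A_{3\ell-1}$, so it is faithful on the quotient. It is also full. Given $\phi:\nu^*F\to\nu^*F'$, let $F''\subset F\oplus F'$ be the preimage of $\nu_*(\operatorname{graph}\phi)$. This is a natural coherent sheaf, and $F\leftarrow F''\to F'$ represents $\phi$.

By Lemma 6.1, each $\mathcal N_\lambda^\Gamma$ with $\ell$ parts is therefore a full subcategory of the heart of $\mathcal Q_{3\ell}$, compatibly with duality. This heart has finite length, as one sees from generic lengths on $j_0$. Each simple object lies in one of these subcategories, since it equals its restriction to the closure of any $3\ell$-dimensional stratum in its support. Lemma 4.1 now gives a surjection
$$\textstyle\bigoplus_\lambda W(\mathcal N_\lambda^\Gamma)\to W(\mathcal Q_{3\ell}).$$

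Each summand is generated by forms on simple objects $E$. Such an $E$ is semisimple in $\mathcal N_\lambda$, because its socle there is $\Gamma$-stable. Pulling back to the torsor shows that the standard class of $(E,G)$ maps to the class of
$$\langle|G|\rangle\,E\otimes k[\Gamma/G].$$
The scalar can be absorbed into the form on $E$.

In characteristic zero, take $G=\Gamma$. In characteristic $p$, the group $W(\mathcal N_\lambda^\Gamma)$ is a module over $W(\mathbb F_p\Gamma)$. By Lemma 6.2, each of its elements is a sum $\sum_Gx_G\otimes k[\Gamma/G]$. Write each $x_G$ as a sum of forms on simple objects. ∎

## 7. Proof of Theorem C

By Propositions 4.2 and 6.3, it suffices to prove that $\int_{X_A}\alpha$ depends only on $\dim A$ when $\alpha$ is the standard class of some $(\lambda,E,G)$. By Proposition 5.2, $E$ is a direct summand of a sum of box products.

The Künneth formula grades the cohomology of a box product on $X^\lambda$ by $\{0,1,2,3\}^\ell$. By (5), morphisms preserve this grading. So it passes canonically to direct summands of sums of box products, and we get
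$$V:=H^{3\ell/2}(X^\lambda,E)=\bigoplus_{\mathbf d=(d_1,\dots,d_\ell)}V_{\mathbf d}.$$
The group $G$ permutes the summands by permuting the entries of $\mathbf d$. Cup product adds multidegrees. Hence the Serre pairing $\beta$ on $V$ pairs $V_{\mathbf d}$ only with $V_{(3-d_1,\dots,3-d_\ell)}$.

By naturality, the value of $E$ on $(X_A)^\lambda=X^\lambda\times\operatorname{Spec}A^{\otimes\ell}$ is pulled back from $X^\lambda$. Therefore
$$\int_{X_A}\alpha=\Big[(V\otimes A^{\otimes\ell})^G,\ \beta\otimes b^{\otimes\ell}\Big],\tag{6}$$
where $b$ is the trace form of $A$ and $G$ permutes the factors of $A^{\otimes\ell}$.

Let $b'$ be any other nondegenerate symmetric form on the vector space $A$. There is $g\in GL(A)$ with
$$b'(x,y)=b(gx,y)=b(x,gy).$$
Define an automorphism $\Phi$ of $V\otimes A^{\otimes\ell}$ as follows: on $V_{\mathbf d}\otimes A^{\otimes\ell}$, apply $g$ to those factors $i$ for which $d_i\le1$. This map is $G$-equivariant. For each $i$, exactly one of $d_i$ and $3-d_i$ is at most 1. Consequently
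$$(\beta\otimes b^{\otimes\ell})(\Phi u,\Phi v)=(\beta\otimes b'^{\otimes\ell})(u,v).$$
So (6) is independent of $b$, and depends only on $\dim A$. ∎

## 8. Proof of Theorem A

Let $k$ again be any perfect field of characteristic $\ne2$. In positive characteristic we use Theorem B, which is proved independently in §9. Put
$$\mathcal V_n=H^*(\mathbf{Hilb}^nX,\hat{\mathcal O}),\qquad z_n=[\mathcal V_n]=\mathrm{DT}_n(X).$$
Thus $z_0=1$ and $\operatorname{rk}z_n=I_n$.

**Step 1: a vanishing statement.** By (3) and the Künneth formula, the graded form of $X\sqcup X$ is
$$\mathcal U_n=\bigoplus_{a+b=n}\mathcal V_a\otimes\mathcal V_b.$$
Exchanging the two copies of $X$ acts by the isometry
$$u\otimes v\longmapsto(-1)^{ab+|u||v|}\,v\otimes u.$$
The sign $(-1)^{ab}$ comes from exchanging the summands in $\det(L^{[a]}\oplus L^{[b]})$. Let $\mathcal U_n^\pm$ be the eigenspaces.

Let $K$ be the perfect closure of an uncountable purely transcendental extension of $k(t)$. The map $W(k(t))\to W(K)$ is injective, since anisotropic forms stay anisotropic under purely transcendental extensions and extensions of odd degree.

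Put $A=K(\sqrt t)$. By Galois descent, the graded form of $X_A$ over $K$ is $(\mathcal U_n^+)_K\oplus\sqrt t\,(\mathcal U_n^-)_K$. Theorem C over $K$, applied to $A$ and $K\times K$, gives
$$[\mathcal U_n^+]+\langle t\rangle[\mathcal U_n^-]=[\mathcal U_n^+]+[\mathcal U_n^-]$$
in $W(K)$, hence in $W(k(t))$. Taking the second residue at $t=0$ yields
$$[\mathcal U_n^-]=0\quad\text{in }W(k).\tag{7}$$

**Step 2: the recursion.** For a graded form $V$ of class $z$, let $\operatorname{Sym}V$ and $\operatorname{Alt}V$ be the $+1$ and $-1$ eigenspaces of the graded flip on $V\otimes V$. Let $\Lambda^2$ be the exterior square operation on $GW(k)$. We claim that in $W(k)$,
$$[\operatorname{Alt}V]=\langle2\rangle\Lambda^2z,\qquad[\operatorname{Sym}V]=\langle2\rangle\Lambda^2z+\operatorname{rk}z.\tag{8}$$
Under orthogonal sums, each side acquires the cross term $\langle2\rangle zz'$. So it suffices to check two cases.

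- For a line in degree zero, the left sides are $0$ and $1$.
- For two dual lines in degrees $\pm i$ with $i>0$, the left sides are $-(-1)^i\langle2\rangle$ and $(-1)^i\langle2\rangle$.

The right sides agree with these, because $\Lambda^2(\pm h)=\mp1$ and $2\langle2\rangle=2$ in $W(k)$.

Each pair $a<b$ contributes $\langle2\rangle z_az_b$ to $[\mathcal U_n^-]$. When $n=2m$, the middle summand contributes $\operatorname{Alt}\mathcal V_m$ for even $m$, and $\operatorname{Sym}\mathcal V_m$ for odd $m$. Multiplying (7) by $\langle2\rangle$ gives, in $W(k)$ and for $n\ge1$,
$$-\sum_{\substack{a+b=n\\0\le a<b}}z_az_b=\begin{cases}0&n\text{ odd},\\ \Lambda^2z_m&n=2m,\ m\text{ even},\\ \Lambda^2z_m+\langle2\rangle I_m&n=2m,\ m\text{ odd}.\end{cases}\tag{9}$$
This determines the Witt class of $z_n$ from $z_0,\dots,z_{n-1}$. An element of $GW(k)$ is determined by its rank and Witt class. So (9) has at most one solution with $z_0=1$ and ranks $I_n$. For $n=1$ it says that $z_1$ is hyperbolic, so $c=-I_1$ is even.

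**Step 3: the solution.** Define $y_n$ in the group ring $\mathbb Z[\langle-1\rangle]$ by setting $\sum_ny_n(-q)^n$ equal to the product in Theorem A. By (1), $y_n$ has rank $I_n$. Let $s_n\in\mathbb Z$ be its image under $\langle-1\rangle\mapsto-1$. Then $\sum_ns_nq^n=M(q^2)^{c/2}$, and hence
$$\Big(\sum_ns_nq^n\Big)^2=M(q^2)^c=\sum_m(-1)^mI_mq^{2m}.$$
Comparing coefficients shows that $-\sum_{a<b,\,a+b=n}s_as_b$ is $0$ for odd $n$, and is $\tfrac12(s_m^2-(-1)^mI_m)$ for $n=2m$.

Write $y_m=u+v\langle-1\rangle$. The Witt class of $\Lambda^2y_m$ is the integer
$$\binom u2+\binom v2-uv=\tfrac12(s_m^2-I_m).$$
For odd $m$ we have $s_m=0$, so $I_m$ is even and $\langle2\rangle I_m=I_m$. Thus the images of the $y_n$ in $GW(k)$ satisfy (9), and they equal the $z_n$. ∎

## 9. Proof of Theorem B

We may assume $k$ is algebraically closed, of odd characteristic $p$. Spin structures play no role here. We first show that $I_n(X)$ depends only on the Chern numbers of $X$.

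**Universal sheaves.** A *family* is a smooth quasi-projective morphism $X\to B$ of relative dimension 3, with $B$ smooth of finite type over $k$. A morphism of families is a map $B'\to B$ together with an étale map $X'\to X\times_BB'$. Repeat the definitions of §§3.1 and 5 for families, taking products, symmetric powers and Frobenius twists relative to $B$. Call the resulting objects *universal* sheaves and bundles.

Every family is étale locally $\mathbb A\times B$. So a universal sheaf is locally the flat pullback of its value on $\mathbb A$. Hence constructions that commute with flat pullback preserve universality. These include kernels, cokernels and the graph construction in Proposition 6.3.

The definition in §3.2 applies to families, and gives $\mathbf{Hilb}^n(\mathbb A)\times B$ for $\mathbb A\times B$. The sheaves $R^a\pi_*\mathcal H^{-b}(\mathcal O_{\mathbf{Hilb}})$ are therefore universal. Virtual Riemann–Roch in virtual dimension zero [FG, Kh] gives
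$$I_n(X)=\chi(\mathbf{Hilb}^nX,\mathcal O)=\sum_{a,b}(-1)^{a+b}\chi\big(S^nX,R^a\pi_*\mathcal H^{-b}(\mathcal O_{\mathbf{Hilb}})\big).\tag{10}$$

Filter universal sheaves by the maximal number of distinct points of a cycle in their support. The proofs of Lemmas 5.1 and 6.1, and the description of the successive quotient hearts in Proposition 6.3, use only translations, étale descent and the constructions just listed. They therefore apply to universal sheaves. So the Grothendieck group of each quotient is generated by equivariant universal bundles $E$.

By Lemma 6.2, this group is rationally generated by the bundles $E\otimes k[\Gamma/G]$ with $p\nmid|G|$. Hence the Grothendieck group of universal sheaves is rationally generated by the sheaves $(\sigma_*E)^G$ with $p\nmid|G|$.

**Chern classes of universal bundles.** We claim that the Chern classes of a universal bundle $E$, pulled back along $X^\ell\to X^\lambda$, are polynomials in the Chern classes of the $\ell$ tangent bundles, with coefficients independent of $X$.

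Given $\ell$ families $X_i\to B$ with sections, pulling $E$ back along the sections gives a vector bundle on $B$. Deform each family to the normal bundle of its section. This gives pointed families over $B\times\mathbb A^1$. By homotopy invariance of Chow groups, the Chern classes are unchanged on replacing each $X_i$ by that normal bundle.

Universality makes the fibre of $E(\mathbb A,\dots,\mathbb A)$ at the origin an algebraic representation of $GL_3^\ell$. When the $X_i$ are vector bundles, our bundle on $B$ is the one associated to this representation. Its Chern classes are universal polynomials, by the splitting principle. Taking $B=X^\ell$ and $X_i=X\times B$, with the tautological sections, proves the claim.

**Dependence on Chern numbers.** Since $p\nmid|G|$, the number $\chi((\sigma_*E)^G)$ is the average over $g\in G$ of the alternating Brauer trace of $g$ on $H^*(X^\lambda,E)$. The Lefschetz–Riemann–Roch theorem [Do] expresses each trace as an integral over the fixed locus of $g$. The integrand is a universal expression in the Chern classes of the tangent bundle of that locus, and of the eigenbundles of $g$ on $E$ and on the normal bundle.

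The fixed locus is a product with one factor $X^{\langle\lambda_i\rangle}$ for each cycle of $g$, and all these bundles on it are universal. Pull the integral back to the corresponding power of $X$; this multiplies it by a power of $p$ independent of $X$. By the claim, it is a universal polynomial in the Chern numbers of $X$. By (10), so is $I_n(X)$.

**Conclusion.** Both sides of (1) now depend only on Chern numbers and are multiplicative under disjoint union. They take values in the torsion-free group $1+q\mathbb Z[[q]]$. The Chern numbers of $\mathbb P^3$, $\mathbb P^2\times\mathbb P^1$ and $(\mathbb P^1)^3$ span $\mathbb Q^3$, so it suffices to treat these three threefolds.

Their derived Hilbert schemes are proper and quasi-smooth over $\mathbb Z$. Hence $R\Gamma(\mathcal O)$ is a perfect complex over $\mathbb Z$ that commutes with base change, and $\chi(\mathcal O)$ is independent of the characteristic. For these threefolds, (1) thus follows from [MNOP]. This proves Theorem B and completes the proof of Theorem A. ∎
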